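# Sharp mixed-norm estimates for $k$-plane transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Drury–Christ conjecture for the $k$-plane transform over every non-archimedean local field, for all $n$ and $k$. Over $\mathbb R$ we show that it follows, with no $\varepsilon$-loss, from the Kakeya maximal conjecture in dimension $n-k+1$, and we prove new ranges unconditionally. We also prove the finite field $k$-plane maximal conjecture of Ellenberg, Oberlin and Tao, and Dhar's conjecture on subsets of $\mathbb Z_p^n$ with large $k$-dimensional sections.

## 1. Introduction

Let $F$ be $\mathbb R$ or a non-archimedean local field. In the second case $O$ is the ring of integers, $\varpi$ is a uniformizer, $\mathbb F_q$ is the residue field, $|\varpi|=1/q$, and $O$ has measure $1$. Vectors and matrices carry the maximum norm. Throughout,
$$1\le k<n,\qquad c=n-k,\qquad d=c+1.$$
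For $A\in F^{c\times k}$ and $b\in F^c$ put
$$T_kf(A,b)=\int_{F^k}f(x,Ax+b)\,dx,\qquad \|G\|_{s,r}=\Big(\int_{\|A\|\le1}\|G(A,\cdot)\|_{L^r(F^c)}^s\,dA\Big)^{1/s}.$$
Finitely many charts $\{\|A\|\le1\}$ cover the Grassmannian, so the estimates below are equivalent to their usual invariant forms. We write $X$ for the X-ray transform $T_1$ on $F^d$.

**Drury–Christ conjecture** [Dr, C1]. *We have*
$$\|T_kf\|_{s,r}\le C\|f\|_{L^p(F^n)}\quad\text{whenever}\quad \frac np-\frac{n-k}r=k,\quad 1\le s\le(n-k)p', \tag{1}$$
*for every $1\le p<n/k$.*

### Previous results

*Over $\mathbb R$.* D. Oberlin and Stein [OS] settled $k=n-1$. Following Drury [Dr], Christ [C1] proved (1) for $p\le\frac{n+1}{k+1}$, and in the full range when $k\ge n/2$. To my knowledge these are still the best ranges for (1).

For larger $p$ there are local estimates with losses. For lines they are due to Wolff [W], Łaba–Tao [LaT] and R. Oberlin [O]. For $k$-planes, [O] reaches $p=n/(k+\frac34)$ when $n-k\ge5$, with non-sharp $r$ and $s$. X-ray estimates imply Kakeya maximal estimates, and [O] remarks that this implication "does not seem to be reversible".

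*Over non-archimedean fields.* Following Arsovski [A], the Kakeya maximal estimate for lines was proved, with logarithmic losses, by Dhar [D1] for $\mathbb Q_p$ and by Salvatore [S] for $\mathbb F_q((t))$. Dhar [D2] bounded the 2-plane maximal operator on $L^{n-1}(\mathbb Z_p^n)$. He deduced that a set with a planar section of measure $\delta^2$ in every direction has measure $\gtrsim\delta^{2(n-1)}$. He conjectured that for all $k\ge2$, sections of measure $\delta^k$ force measure $\gtrsim\delta^n$.

*Over finite fields.* Ellenberg, Oberlin and Tao proved the Kakeya maximal estimate and conjectured its $k$-plane version [EOT, Conjecture 4.13]. They proved a mixed-norm variant of it. The special case of a set with a rich plane in every direction is proved in [EE, DDL].

### New results

**Theorem 1.** *Over every non-archimedean local field, (1) holds for all $1\le k<n$ and $1\le p<n/k$.*

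**Theorem 2.** *Let $F=\mathbb R$.*

*(a) The Kakeya maximal conjecture in $\mathbb R^{n-k+1}$ implies (1) for all $1\le p<n/k$. In particular, the X-ray conjecture and the Kakeya maximal conjecture are equivalent in each dimension.*

*(b) Unconditionally, (1) holds for $p<\frac{4n+3}{4k+3}$ if $n-k\ge5$, and for $p<\frac52$ if $(n,k)=(3,1)$.*

A proof of the Kakeya maximal conjecture in $\mathbb R^3$ has been announced by OpenAI; see the report [R]. We do not use it. If it is correct, part (a) gives the full X-ray conjecture in $\mathbb R^3$.

**Theorem 3** (the Ellenberg–Oberlin–Tao conjecture). *For $f:\mathbb F_q^n\to\mathbb C$, $1\le p\le n/k$ and $1\le s\le(n-k)p'$,*
$$\Big(\mathbb E_{V\in \mathrm{Gr}(\mathbb F_q^n,k)}\Big(\max_z\sum_{v\in z+V}|f(v)|\Big)^s\Big)^{1/s}\le C_n\|f\|_{\ell^p}.$$

**Theorem 4.** *Let $F$ be non-archimedean, $k\ge2$, and $Mf(A)=\sup_bT_k|f|(A,b)$ for $\|A\|\le1$.*

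*(a) For Borel sets $S\subset O^n$ we have $\|M1_S\|_1\le C|S|^{k/n}$. In particular, Dhar's conjecture above holds.*

*(b) $M$ is bounded from $L^p(O^n)$ to $L^n$ if and only if $p>n/k$.*

### Method

We start from the key idea of [D1]: grade the rank in the polynomial method, and use a random symmetry to count each graded piece in proportion to the density of rich directions. This gives an estimate for lines with the sharp powers of both richness and density (§2).

Written in terms of entropy (§3), an estimate with these powers can be summed over the $k$ columns of $A$ with no loss (§4). We remove the logarithmic and $\varepsilon$-losses by a random walk along the lines (§6). The last two steps are the main new ingredients, and they work over $\mathbb R$ as well.

Constants may depend on $F$, $n$ and the exponents. Over $\mathbb F_q$ they do not depend on $q$.

## 2. The graded rank argument

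Here $F$ is non-archimedean, with valuation $v$. Up to the power of $j$, the next proposition is in [D1] for $\mathbb Q_p$ and in [S] for $\mathbb F_q((t))$. We run Dhar's argument for all $F$ at once. As in [S], Lubin–Tate torsion points replace Arsovski's roots of unity.

**Proposition 5.** *Let $j\ge1$ and $S\subset(O/\varpi^j)^d$. For $a\in O^c$ let $m(a)=\max_b\#\{x:(x,ax+b)\in S\}$. Then*
$$\int_{O^c}m(a)^d\,da\le d\,(cj)^c\,|S|.$$

*Proof.* We use the following facts from [LuT]. There is a formal $O$-module with addition $\oplus$ and endomorphisms $[a]U=aU+\cdots$, where $[\varpi]U=\varpi U+U^q$. There is also a finite totally ramified extension of $F$, with integers $O'$ and maximal ideal $\mathfrak m$, and an injective module map $e:O/\varpi^j\to(\mathfrak m,\oplus)$. Since $(U\oplus U')-U$ is $U'$ times a unit, in $\mathbb F_q[[U]]$ we have
$$\operatorname{ord}\big([a]U-[a']U\big)=q^{v(a-a')}. \tag{2}$$

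*Upper bound on the rank.* For $P\in O'[U,Y_1,\dots,Y_c]$, let $P^\sharp(a)$ be the image of $P(U,[a_1]U,\dots,[a_c]U)$ in $\mathbb F_q[[U]]/(U^{m(a)})$. Let $W$ be the $\mathbb F_q$-space of all functions $P^\sharp$.

Suppose that $P$ vanishes on $e(S)$, and let $b$ be optimal for $a$. The series $P(U,[a]U\oplus e(b))\in O'[[U]]$ has $m(a)$ distinct zeros in $\mathfrak m$. Its reduction is therefore divisible by $U^{m(a)}$, so $P^\sharp=0$. Thus $W$ is a quotient of a submodule of $(O')^S$, and $\dim W\le|S|$.

*A graded family.* Choose residue representatives $\tau_0=0,\tau_1,\dots,\tau_{q-1}$. For $i=\sum i_tq^t$ in base $q$, put $\alpha_i=\sum\tau_{i_t}\varpi^t$, and let $N_i(Y)=\prod_{i'<i}(Y-[\alpha_{i'}]U)$. For $a\in O$, at least $\lfloor i/q^t\rfloor$ of the $\alpha_{i'}$ with $i'<i$ are congruent to $a$ modulo $\varpi^t$, with equality when $a=\alpha_i$. So (2) gives, in $\mathbb F_q[[U]]$,
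$$N_i([a]U)=U^{\nu_i}\big(\phi_i(a)+O(U)\big),\qquad \nu_i=i+\sum_{t\ge1}(q^t-q^{t-1})\lfloor i/q^t\rfloor.$$
Here $\phi_i(\alpha_i)\ne0$, and $\phi_i(\alpha_{i'})=0$ for $i'<i$. Also $\nu_i\le ji$ for $i<q^j$.

For $0\le l<q^j$ put $D_l=\lfloor l/(cj)\rfloor+1$ and $\Gamma_l=\{\alpha_i:i<D_l\}^c$. If $\gamma_1,\dots,\gamma_c<D_l$, then $\sum\nu_{\gamma_i}\le l$. Hence $W$ contains a function of the form
$$U^l\Big(\prod_i\phi_{\gamma_i}(a_i)+O(U)\Big).$$
By triangularity, these leading coefficients span all functions on $\Gamma_l$. Filtering $W$ by powers of $U$, we obtain
$$|S|\ge\sum_l\#\{a\in\Gamma_l:m(a)>l\}.$$

*Random symmetry.* The shear $(x,y)\mapsto(x,y+ux)$ preserves $|S|$ and translates $m$ by $u$. Averaging over $u\in O^c$ gives $|S|\ge\int\sum_{l<m(a)}D_l^c\,da$. Since $D_l\ge(l+1)/(cj)$, the result follows. ∎

Consequently, if $f$ is supported in $O^d$ and constant on cosets of $\varpi^jO^d$, then
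$$\|Xf\|_{d,\infty}\le Cj^2\|f\|_d. \tag{3}$$
To see this, view $f$ as a function on $(O/\varpi^j)^d$ with $\ell^d$ norm $1$. Values below $q^{-j}$ contribute at most $1$ to any line sum. Apply Proposition 5 to the remaining $O(j)$ dyadic level sets.

## 3. Entropy formulation

We write $h$ for differential entropy and $H$ for Shannon entropy. A random vector is *regular* if it is bounded and has a density with finite entropy. Marginals of regular vectors are regular, as are almost all their conditional laws given some of the coordinates.

We use the chain rule, data processing, change of variables, and the following standard facts.

* **(E1)** Gibbs' inequality: $h(U)+\mathbb E\log G(U)\le\log\int G$, with equality if the density of $U$ is proportional to $G$.
* **(E2)** Conditioning on a discrete variable $\lambda$ lowers an entropy by an amount in $[0,H(\lambda)]$.
* **(E3)** If $R$ is integer valued and $\nu$ is $\mathcal C$-measurable, then $H(R\mid\mathcal C)\le\theta\,\mathbb E|R-\nu|+C_\theta$ for every $\theta>0$. This is (E1) with $G=e^{-\theta|R-\nu|}$.
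* **(E4)** If $\mathbf i$ is the logarithm of a joint density divided by the product of its two marginals, then $\mathbb E|\mathbf i|\le\mathbb E\,\mathbf i+2$. This holds because $\mathbb Ee^{-\mathbf i}\le1$.

A *flag* is a regular random triple $(A,b,x)\in F^{c\times k}\times F^c\times F^k$. Its plane is $\pi=(A,b)$ and its point is $z=(x,Ax+b)$. Define
$$\Delta=n\,h(x\mid\pi)+h(A)-k\,h(z),\qquad I=I(z;A)=h(z)-h(x\mid\pi)-h(b\mid A).$$
The last equality holds because $(A,b,x)\mapsto(A,z)$ preserves measure. A *line flag* is a flag for lines in $F^d$, and we then write $a$ for $A$.

The next lemma is the usual duality between norm and entropy inequalities; compare [CC]. Put
$$\Phi=h(x\mid\pi)+\tfrac1rh(b\mid A)+\tfrac1sh(A)-\tfrac1ph(z).$$

**Lemma 6.** *Let $1\le p,s,r<\infty$.*

*(i) If $\|T_kf\|_{s,r}\le K\|f\|_p$ for all $f$ supported in the unit ball, then $\Phi\le\log K$ for all flags with $\|A\|,\|z\|\le1$.*

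*(ii) If $\Phi\le\log K$ for all flags, then $\|T_kf\|_{s,r}\le K\|f\|_p$ for all $f$.*

*The same holds over $\mathbb F_q$ with counting measures and no support restrictions. There $r=\infty$ is allowed.*

*Proof.* Let $f\ge0$ and $G(A)=\|T_kf(A,\cdot)\|_r$. Apply (E1) in $x$ with weight $f$, in $b$ with weight $(T_kf)^r$, and in $A$ with weight $G^s$. This gives
$$\mathbb E\log f(z)+\tfrac1ph(z)+\Phi\le\log\|T_kf\|_{s,r}. \tag{4}$$
For (i), let $f^p$ be the density of $z$.

For (ii) we may take $f\ge0$ nonzero, bounded and compactly supported. Then $G$ is bounded above and below on $\|A\|\le1$. The flag with density proportional to $1_{\|A\|\le1}G^{s-r}(T_kf)^{r-1}f$ is therefore regular, and it gives equality in (4). Finally, $\mathbb E\log f(z)+h(z)/p\le\log\|f\|_p$ by (E1).

Over $\mathbb F_q$ with $r=\infty$, the step in $b$ is trivial. It is an equality when $b$ is chosen to maximize $T_kf(A,\cdot)$. ∎

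For $\eta\ge0$, define the *$\eta$-exponents* by
$$p=\frac{n+\eta}{k+\eta},\qquad s=n+\eta,\qquad r=\frac{n+\eta}\eta.$$
For these exponents,
$$(n+\eta)\Phi=\Delta-\eta I. \tag{5}$$
As $\eta$ ranges over $(0,\infty)$, they are exactly the exponents in (1) with $1<p<n/k$ and $s=(n-k)p'$. Smaller $s$ follows from Hölder's inequality, and $p=1$ is Fubini's theorem. So the conjecture follows if $\Delta\le\eta I+C_\eta$ for every $\eta>0$.

## 4. From lines to planes

**Proposition 7.** *Work over $F$ or $\mathbb F_q$, and let $\eta\ge0$. If $\Delta\le\eta I+K$ for all line flags in dimension $d=n-k+1$, then $\Delta\le\eta I+kK$ for all $k$-plane flags in dimension $n$.*

*Proof.* Let $A_1,\dots,A_k$ be the columns of $A$. Put $u_j=h(x_j\mid x_{>j},\pi)$, so that $u:=h(x\mid\pi)=\sum_ju_j$.

Fix $j$, and let $\mathcal C=(A_{<j},x_{>j})$ and $b_j=b+\sum_{i>j}A_ix_i$. Conditionally on $\mathcal C$, the triple $(A_j,b_j,x_j)$ is a line flag. Writing $z=(x,y)$, its point is
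$$\zeta=\Big(x_j,\ y-\sum_{i<j}A_ix_i\Big).$$
Since $h(x_j\mid A_j,b_j,\mathcal C)\ge u_j$, the hypothesis gives
$$d\,u_j+h(A_j\mid\mathcal C)\le h(\zeta\mid\mathcal C)+\eta I(\zeta;A_j\mid\mathcal C)+K.$$
Add $h(x_{>j}\mid A_{<j})$ to both sides. On the left,
$$h(A_j\mid\mathcal C)+h(x_{>j}\mid A_{<j})=h(A_j\mid A_{<j})+h(x_{>j}\mid A_{\le j})\ge h(A_j\mid A_{<j})+\sum_{i>j}u_i.$$

Given $A_{<j}$, the map $z\mapsto(x_{<j},\zeta,x_{>j})$ is a measure-preserving bijection. Also, $(\zeta,\mathcal C)$ is a function of $(x_{\ge j},\pi)$. Hence on the right,
$$h(\zeta,x_{>j}\mid A_{<j})=h(z\mid A_{<j})-h(x_{<j}\mid\zeta,\mathcal C)\le h(z)-\sum_{i<j}u_i,$$
$$I(\zeta;A_j\mid\mathcal C)\le I(\zeta,x_{>j};A_j\mid A_{<j})\le I(z;A_j\mid A_{<j}).$$
Combining these,
$$c\,u_j+u+h(A_j\mid A_{<j})\le h(z)+\eta I(z;A_j\mid A_{<j})+K.$$
Now sum over $j$, using the chain rule and $c+k=n$. ∎

**Proof of Theorem 3.** The finite field Kakeya maximal theorem [EOT, Theorem 1.3], reproved in [D1] by the graded argument, gives
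$$\sum_a\max_b|Xf(a,b)|^d\le C_d\,q^c\sum_z|f(z)|^d.$$
By Lemma 6, line flags satisfy $\Delta\le\log(C_dq^c)$. Proposition 7 with $\eta=0$, followed by Lemma 6, yields
$$\sum_A\max_b|T_kf(A,b)|^n\le C_d^k\,q^{kc}\,\|f\|_{n/k}^n.$$
The Grassmannian has at least $q^{kc}$ points and is covered by $\binom nk$ coordinate charts. This proves the case $(p,s)=(n/k,n)$. Interpolate with the trivial case $(1,\infty)$, and use Hölder's inequality for smaller $s$. ∎

## 5. Local estimates for lines

Consider the local estimate
$$\|Xf\|_{s,r}\le C\|f\|_p\qquad\text{for $f$ supported in the unit ball of }F^d.$$
We say that **Loc$(\eta)$** holds if the reciprocals of the $\eta$-exponents for lines in $F^d$ are a limit of triples $(1/p,1/s,1/r)\in(0,1]^3$ for which this estimate is true.

Let $\delta_j=q^{-j}$, or $2^{-j}$ over $\mathbb R$. Let $E_j$ average over the standard cubes of side $\delta_j$ in the unit ball. Put $P_0=E_0$ and $P_j=E_j-E_{j-1}$. We need the standard estimate
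$$\|T_lP_jf\|_{2,2}\le C\delta_j^{l/2}\|f\|_2, \tag{6}$$
for all $l$ in the non-archimedean case and for $l=1$ over $\mathbb R$.

It is trivial for $j=0$, so let $j\ge1$. The Fourier transform of $T_lg(A,\cdot)$ is $\hat g(-A^{\mathsf T}\nu,\nu)$. In the non-archimedean case this gives
$$\|T_lg\|_{2,2}^2=\int_{\|\xi\|\le\|\nu\|}|\hat g(\xi,\nu)|^2\|\nu\|^{-l}\,d\xi\,d\nu,$$
and $\widehat{P_jf}$ is supported on $\|(\xi,\nu)\|=q^j$. Over $\mathbb R$ it gives $\|Xg\|_{2,2}\lesssim\|g\|_{\dot H^{-1/2}}$. Poincaré's inequality gives $\|P_jf\|_{\dot H^{-1}}\lesssim\delta_j\|f\|_2$, and (6) follows by Cauchy–Schwarz.

**Lemma 8.** *Loc$(0)$ holds over non-archimedean fields. It holds in $\mathbb R^d$ if the Kakeya maximal conjecture does. Unconditionally, Loc$(1/3)$ holds in $\mathbb R^3$, and Loc$(3/4)$ holds in $\mathbb R^d$ for $d\ge6$.*

*Proof.* For $d\ge6$, [O, Theorem 1.1] gives the local estimate with
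$$(p,s,r)=\Big(\tfrac{4d+3}7,\ \tfrac{4d+3}4-\varepsilon,\ \tfrac{4d+3}3-\varepsilon\Big)$$
for every $\varepsilon>0$. This is Loc$(3/4)$.

In the other three cases, $XP_j$ has norm $O_\varepsilon(\delta_j^{-\varepsilon})$ at the $\eta$-exponents, for every $\varepsilon>0$:

* Over non-archimedean fields this is (3).
* The Kakeya maximal conjecture says that the maximal average over $\delta$-tubes has $L^d(\mathbb R^d)\to L^d(S^{d-1})$ norm $O_\varepsilon(\delta^{-\varepsilon})$. For $\delta\approx\delta_j$, this maximal function dominates $\sup_b|XP_jf|$ up to a constant.
* In $\mathbb R^3$, Wolff [W] proved $\|Xg\|_{10/3,10}\le C_\varepsilon\|g\|_{W^{\varepsilon,5/2}}$ for $g$ supported in a fixed ball. Apply this to a mollification of $|P_jf|$ at scale $\delta_j$.

Interpolate with (6), using the mixed-norm Riesz–Thorin theorem [BP]. At each point strictly between the $\eta$-exponents and $(2,2,2)$, the norms of $XP_j$ decay geometrically. Summing over $j$ gives the local estimate at that point. ∎

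**Lemma 9.** *Assume Loc$(\eta)$, and let $\theta>0$. Every line flag with $\|a\|,\|z\|\le1$ satisfies*
$$\Delta\le(\eta+\theta)I-\theta h(z)+C_\theta.$$

*Proof.* The entropies $h(z)$, $h(a)$, $h(b\mid a)$ and $h(x\mid\pi)$ are all at most $C$. So we may assume $\Delta\ge0$. The definitions of $\Delta$ and $I$ then give $h(a)\ge h(z)-C$ and $h(b\mid a)\ge h(z)-I-C$. Hence
$$|h(z)|+|h(a)|+|h(b\mid a)|\le I-3h(z)+C.$$
Apply Lemma 6(i) at exponents sufficiently close to the $\eta$-exponents. By (5), $\Delta-\eta I$ is at most $\theta/3$ times the left side above, plus $C_\theta$. ∎

## 6. Removing the losses

**Theorem 10.** *Assume Loc$(\eta)$, and let $\eta'>\eta$. Then $\Delta\le\eta'I+C$ for all line flags.*

The task is to remove the term $-\theta h(z)$ and the support condition from Lemma 9. A random walk along the lines will supply affine coordinates in which $-h(z)=O(1+I)$. The walk is an entropy version of Christ's method of refinements [C2].

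We use the Hardy–Littlewood–Sobolev inequality on $F$, which is a case of the weak Young inequality. For probability densities $g_0,g_1$ and $\mu_0,\mu_1>0$ with $\mu_0+\mu_1<1$, it states that
$$\iint g_0(x)^{1-\mu_0}g_1(x')^{1-\mu_1}|x-x'|^{-\mu_0-\mu_1}\,dx\,dx'\le C. \tag{7}$$

**Lemma 11.** *Let $z_0,\dots,z_m\in F^m$ be identically distributed and jointly regular. Put $\tau=(m+1)h(z_0)-h(z_0,\dots,z_m)$. Then*
$$\mathbb E\log|\det(z_1-z_0,\dots,z_m-z_0)|\ge h(z_0)-2m\tau-C_m.$$

*Proof.* By (E1) and (7) with $\mu_0=\mu_1=1/4$, every regular pair of scalars satisfies
$$\mathbb E\log|U-V|\ge2h(U,V)-\tfrac32\big(h(U)+h(V)\big)-C. \tag{8}$$

We induct on $m$, the case $m=0$ being trivial. Write $z_i=(z_i',y_i)$ with $y_i\in F$, and put $\beta=h(y_0\mid z_0')$. The determinant equals $\sum_i c_iy_i$, where $\pm c_i$ is the corresponding determinant of the points $z_j'$, $j\ne i$. The total correlation $\tau$ does not increase on passing to a subfamily or to projections. So by induction,
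$$\mathbb E\log|c_i|\ge h(z_0')-2(m-1)\tau-C.$$

Let $\mathcal C=(z_0',z_1',z_2,\dots,z_m)$. Then $h(y_i\mid\mathcal C)\le\beta$ for $i=0,1$. Subadditivity applied to $h(\mathcal C)$ gives $h(y_0,y_1\mid\mathcal C)\ge2\beta-\tau$. Apply (8) conditionally on $\mathcal C$, with $U=c_0y_0$ and $V=-\sum_{i\ge1}c_iy_i$. This gives
$$\mathbb E\log\Big|\sum_ic_iy_i\Big|\ge\beta-2\tau+\tfrac12\mathbb E\log|c_0c_1|-C,$$
which completes the induction. ∎

**Proof of Theorem 10.** Given a line flag, form the stationary Markov chain
$$z_0,\ \pi_1,\ z_1,\ \pi_2,\ z_2,\ \dots$$
in which each adjacent point–line pair has the law of $(z,\pi)$. Let $a_i$ be the slope of $\pi_i$, and let $x_i$ be the first coordinate of $z_i$. Put
$$t_i=x_i-x_{i-1},\qquad v_i=(1,a_i),\qquad w_i=z_i-z_{i-1}=t_iv_i,$$
$$J=I(z_0;z_1),\qquad \kappa=\mathbb E\log|t_1|-h(x\mid\pi),\qquad L=1+I.$$
The letter $\rho$ denotes the density of the variables shown.

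*Step 1: an identity.* For $i=0,1$ let $\xi_i=\log\big(|t_1|\,\rho(x_i\mid\pi_1)\big)$, so that $\mathbb E\xi_i=\kappa$. Given $\pi_1$, the variables $x_0,x_1$ are independent with the same law. So (7) gives
$$\mathbb Ee^{-(2\xi_0+\xi_1)/4}\le C,\qquad \mathbb Ee^{-(\xi_0+2\xi_1)/4}\le C.$$
The negative parts of $2\xi_0+\xi_1$ and $\xi_0+2\xi_1$ thus have bounded means. It follows that $\log|t_1|$ is integrable, $\kappa\ge-C$, and $\mathbb E|\xi_i|\le C(1+|\kappa|)$.

The map $(t,a)\mapsto t(1,a)$ has Jacobian $|t|^c$, so
$$\rho(z_0,z_1)=\rho(z_0,a_1)\,\rho(x_1\mid\pi_1)\,|t_1|^{-c}.$$
Put $\mathbf i=\log\frac{\rho(z_0,a_1)}{\rho(z_0)\rho(a_1)}$ and $\mathbf j=\log\frac{\rho(z_0,z_1)}{\rho(z_0)\rho(z_1)}$. Then
$$d\log|t_1|-\log\rho(a_1)+\log\rho(z_1)=\mathbf i-\mathbf j+\xi_1. \tag{9}$$
Taking expectations shows that $J$ is finite and
$$\Delta=I-J-c\kappa. \tag{10}$$

This identity shows that *$\Delta$ and $I$ are unchanged by any invertible affine map of $F^d$ that keeps the slopes bounded.* Indeed, such a map acts on $(z,a)$ with Jacobian bounded above and below, so it preserves regularity. It preserves the mutual informations $I$ and $J$. It preserves $\kappa$ because it reparametrizes each line affinely.

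From now on assume $\Delta\ge0$, since otherwise there is nothing to prove. Then (10) gives $J+|\kappa|\le CL$. By (E4), the left side of (9) has $L^1$ norm at most $CL$. By the symmetry of $(z_0,\pi_1,z_1)$, the same is true with $z_0$ in place of $z_1$. Subtracting gives $\mathbb E|\log\rho(z_0)-\log\rho(z_1)|\le CL$. By stationarity and the triangle inequality,
$$\mathbb E\,\big|\,d\log|t_i|-\log\rho(a_i)+\log\rho(z_0)\,\big|\le CiL. \tag{11}$$

*Step 2: the first $d$ steps span a large volume.* Let $g$ be the matrix with columns $w_1,\dots,w_d$. By the Markov property, $z_0,\dots,z_d$ have total correlation $dJ$. Lemma 11 gives
$$\mathbb E\log|\det g|\ge h(z)-CL. \tag{12}$$

*Step 3: the first $N$ steps do not span much more.* Fix $N>d$. Let $V$ be the maximum of $|\det(w_i)_{i\in K}|$ over all $d$-element sets $K\subset\{1,\dots,N\}$. We claim that
$$\mathbb E\log V\le h(z)+C_NL. \tag{13}$$

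Write $\mathbf a=(a_1,\dots,a_N)$ and $\mathbf t=(t_1,\dots,t_N)$. The Markov property gives
$$h(\mathbf a,\mathbf t\mid z_0)=N\big(h(a)-I+h(x\mid\pi)\big).$$
Since $h(\mathbf a\mid z_0)\le Nh(a)$, we get
$$h(\mathbf t\mid z_0,\mathbf a)\ge\sum_{i\le N}\mathbb E\log|t_i|-N(I+\kappa).$$
Put $\ell_i=\lceil\log|t_i|\rceil$ and $\mathcal C=(z_0,\mathbf a,\ell_1,\dots,\ell_N)$. By (11) and (E3), $H(\ell_i\mid z_0,a_i)\le C_NL$. So (E2) gives
$$h(\mathbf t\mid\mathcal C)\ge\mathbb E\sum_{i\le N}\ell_i-C_NL.$$

Choose $K$, as a function of $\mathcal C$, to maximize $|\det(v_i)_{i\in K}|\prod_{i\in K}e^{\ell_i}$. This maximum is at least $V$, and $V\ge|\det g|>0$ almost surely. Since $|t_i|\le e^{\ell_i}$,
$$h(\mathbf t_{K^c}\mid\mathcal C)\le\mathbb E\sum_{i\notin K}\ell_i+C_N.$$
Given $\mathcal C$ and $\mathbf t_{K^c}$, the point $z_N=z_0+\sum t_iv_i$ is an invertible affine function of $\mathbf t_K$. Therefore
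$$\begin{aligned}
h(z)\ge h(z_N\mid\mathcal C,\mathbf t_{K^c})&=h(\mathbf t\mid\mathcal C)-h(\mathbf t_{K^c}\mid\mathcal C)+\mathbb E\log|\det(v_i)_{i\in K}|\\
&\ge\mathbb E\log V-C_NL.
\end{aligned}$$
This proves (13).

*Step 4: conditioning on the first $d$ steps costs little.* Let $\sigma=(z_0,\dots,z_d)$, and put $m_i=I(\sigma;z_i)$ for $i>d$. Then $m_{d+1}=J$, and data processing gives
$$m_i\ge I(\sigma;\pi_{i+1})\ge m_{i+1}\ge0.$$
Choose $i\in\{d+1,\dots,N\}$ with $m_i-m_{i+1}\le J/(N-d)$. Put $(z_*,\pi_*)=(z_i,\pi_{i+1})$, with slope $a_*$ and first coordinate $x_*$. This pair has the law of the original flag, and $\sigma\to z_*\to\pi_*$ is a Markov chain. Hence
$$I(x_*;\sigma\mid\pi_*)=m_i-I(\sigma;\pi_*)\le\frac J{N-d},\qquad I(a_*;\sigma)\le I(z_*;\sigma)\le J.$$
It follows that
$$d\,h(x_*\mid\pi_*,\sigma)+h(a_*\mid\sigma)-h(z_*\mid\sigma)\ge\Delta-\frac{dJ}{N-d}, \tag{14}$$
$$I(z_*;a_*\mid\sigma)=I-I(a_*;\sigma)\le I. \tag{15}$$

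*Step 5: rescaling.* Fix $\omega\in F$ with $|\omega|>1$. Let $R$ be the least nonnegative integer with $\|g^{-1}(z_*-z_0)\|\le|\omega|^R$. Cramer's rule gives $\|g^{-1}(z_*-z_0)\|\le NV/|\det g|$. By (12) and (13),
$$\mathbb ER\le C_NL.$$
Let $\lambda$ consist of $R$ and the index of the first largest coordinate of $g^{-1}(1,a_*)$. By (E3), for every $\theta\in(0,1]$,
$$H(\lambda)\le\theta C_NL+C_\theta.$$
Let $\Pi$ be the transposition that moves this coordinate to the first place.

Condition on $(\sigma,\lambda)$. The conditional flag is almost surely regular, because its mean entropy has dropped by at most $J+H(\lambda)$. Apply the affine map
$$z\mapsto\omega^{-R}\,\Pi\,g^{-1}(z-z_0),$$
which is now deterministic. The image is a line flag whose point and slope both have norm at most $1$.

Let $\bar\Delta$, $\bar I$ and $\bar h$ be the averages over $(\sigma,\lambda)$ of its quantities $\Delta$, $I$ and $h(z)$. By affine invariance, (E2), (14) and (15),
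$$\bar\Delta\ge\Delta-\frac{dJ}{N-d}-(d+1)H(\lambda),\qquad \bar I\le I+H(\lambda).$$
Using (13), $|\det g|\le V$, and the bound on $H(\lambda)$ with $\theta=1$, we also have
$$\bar h\ge h(z)-J-H(\lambda)-\mathbb E\log|\det g|-d\log|\omega|\;\mathbb ER\ge-C_NL.$$
Averaging Lemma 9 gives $\bar\Delta\le(\eta+\theta)\bar I-\theta\bar h+C_\theta$. Altogether,
$$\Delta\le\eta I+\Big(\frac C{N-d}+\theta C_N\Big)(1+I)+C_\theta.$$
Choose $N$ large, and then $\theta$ small, so that the first bracket is at most $\eta'-\eta$. ∎

**Proof of Theorems 1 and 2.** Assume Loc$(\eta)$ in dimension $d=n-k+1$. Theorem 10 and Proposition 7 give $\Delta\le\eta'I+C$ for all $k$-plane flags in $F^n$ and each $\eta'>\eta$. By (5) and Lemma 6(ii), estimate (1) holds for all $p<\frac{n+\eta}{k+\eta}$. Lemma 8 supplies $\eta=0$, $3/4$ and $1/3$ in the stated cases. ∎

## 7. Proof of Theorem 4

We combine Theorem 1 with the frequency decomposition used in [B, D2]. By outer regularity and monotone convergence, it suffices to treat locally constant $f\ge0$ and compact open $S$. Then $Mf\le\sum_j\sup_b|T_kP_jf|$.

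If $g$ is constant on balls of radius $\delta$, then so is $T_kg(A,\cdot)$. Its supremum is therefore at most $\delta^{-c/r}$ times its $L^r$ norm. For such $g$, Theorem 1 gives
$$\|T_kg\|_{n,\infty}\le C\delta^{k-n/p}\|g\|_p\qquad(1\le p<n/k). \tag{16}$$
This holds for all $n$ and $k$, including lines in $F^d$.

We claim that if $k\ge2$, then for some $p_0>n/k$,
$$\|T_kP_jf\|_{1,\infty}\le C\delta_j^{k-n/p_0}\|f\|_{p_0}. \tag{17}$$
Put $l=k-1$, so that $n-l=d$, and consider the estimate
$$\|T_lP_jf\|_{1,r}\le C\delta_j^{\,l+d/r-n/p}\|f\|_p. \tag{18}$$
By Theorem 1 it holds on the segment $n/p-d/r=l$, $1\le p<n/l$. The point $(1/p,1/r)=(k/n,1/d)$ is interior to this segment. By (6), it also holds at $p=r=2$, which lies on the side $n/p-d/r<l$. By interpolation, (18) holds at
$$(1/p_0,1/r_0)=(k/n-\varepsilon,\ 1/d+\varepsilon)$$
for small $\varepsilon>0$.

Let $B\in O^{d\times l}$ have first row $\beta$ and remaining rows $B'$. A change of variables gives
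$$X\big[T_lf(B,\cdot)\big](a,b)=T_kf\big((B'-a\beta,\ a),\ b\big).$$
If $B$ and $a$ are independent and uniform, the matrix $(B'-a\beta,\ a)$ is uniform in $O^{c\times k}$. Since $r_0<d$, estimate (16) for lines gives
$$\|T_kP_jf\|_{1,\infty}\le C\delta_j^{1-d/r_0}\|T_lP_jf\|_{1,r_0}.$$
Together with (18), this proves (17).

*(a)* By (16) with $p=1$, and by (17),
$$\|M1_S\|_1\le C\sum_j\min\big(\delta_j^{k-n}|S|,\ \delta_j^{k-n/p_0}|S|^{1/p_0}\big)\le C|S|^{k/n}.$$
The last step sums two geometric series that meet at $\delta_j^n\approx|S|$. If $M1_S\ge\delta^k$ in every direction, it follows that $|S|\gtrsim\delta^n$.

*(b)* Consider the norm of $T_kP_j$ from $L^p(O^n)$ to $\|\cdot\|_{s,\infty}$ as a function of $(1/p,1/s)$.

* At $(k/n,1/n)$ it is $O_\varepsilon(\delta_j^{-\varepsilon})$, by (16) and Hölder's inequality.
* At $(0,0)$ it is $O(1)$.
* At $(1/p_0,1)$ it decays geometrically, by (17).

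For $p$ slightly larger than $n/k$, the point $(1/p,1/n)$ is interior to the triangle with these vertices. So the norms at that point are summable in $j$. Larger $p$ follow from Hölder's inequality.

For the converse, take $f=\sum_{j<N}\delta_j^{-k}1_{\|z\|\le\delta_j}$. Then $Mf\ge N$, while $\|f\|_{n/k}\approx N^{k/n}$. So $M$ is unbounded for $p\le n/k$. ∎

**Remark.** The strong bound at $p=n/k$, proposed in [D2, Conjecture 1.7], is therefore false, and (b) gives the exact range.

The set conjecture was also posed in [D2] over $\hat{\mathbb Z}$, where it fails. Let $S$ be the union of $\ell\hat{\mathbb Z}^n$ over primes $\ell\in[D,2D]$. Then $|S|\lesssim D^{1-n}$, while every $k$-dimensional subspace meets $S$ in measure $\gtrsim D^{1-k}/\log D$. The conjecture would give $|S|\ge D^{n/k-n-o(1)}$, which is impossible for large $D$.
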